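\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[round]{natbib}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{exmp}{Example}[section]

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Choose at Random: Random Euclidean Sections of $\ell_p^n$\\ Are Nearly Optimal Unless $p$ Is Even}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $p>2$, a random subspace of $\ell_p^n$ is $(1+\eps)$-Euclidean up to dimension of order $\min\{\eps^2n,(\eps n)^{2/p}\}$. This estimate is known to be sharp for random subspaces, which leaves open whether a designed subspace can be much larger. We show that it cannot when $p$ is not an even integer: the same expression bounds the dimension of \emph{every} $(1+\eps)$-Euclidean subspace, up to powers of $\log(1/\eps)$. In particular, for fixed $\eps$ and large $n$, the optimal dimension in Dvoretzky's theorem for $\ell_p^n$ is $(\eps n)^{2/p}$ within a factor $O(\log^2(1/\eps))$. The restriction on $p$ is necessary. For every even $p\geq4$ we construct subspaces that beat the random ones by a power of $1/\eps$.
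\end{abstract}

\section{Introduction}

The standard way to find an almost Euclidean subspace of a normed space is to choose one at random \citep{milman,flm}. For $\ell_p^n$ with $2<p<\infty$, the performance of this method is well understood \citep{pvz,pv}. It achieves distortion $1+\eps$ in dimension
\begin{align}
\label{eq:random}
k\asymp\min\left\{\eps^2n,\ (\eps n)^{2/p}\right\}.
\end{align}
When $\eps$ is fixed and $n$ is large, the second term is the relevant one. It has been known since the 1970s that no subspace can improve on the factor $n^{2/p}$ \citep{bdgjn}. That argument, however, gives nothing better as $\eps\to0$, and the factor $\eps^{2/p}$ has been shown to be necessary only for random constructions. Whether it belongs to the space $\ell_p^n$ or to the method is the question of the optimal dependence on $\eps$ in the existential form of Dvoretzky's theorem for $\ell_p^n$.

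To see what is at stake, take an $n\times k$ Gaussian matrix with rows $a_1,\ldots,a_n$. For a typical unit vector $y$, the sum $\sum_i|\ip{a_i}{y}|^p$ is of order $n$. If $y$ is aligned with one of the rows, that row adds about $k^{p/2}$, while the others behave as before. This forces $\eps\gtrsim k^{p/2}/n$. In a designed matrix the other rows might compensate for the excess. For $p=4$ they can do so exactly: $\ell_2^k$ embeds \emph{isometrically} into $\ell_4^n$ with $n=O(k^2)$ \citep{konig}, and there is no dependence on $\eps$ at all.

We prove that such compensation is essentially impossible when $p$ is not an even integer. As a result, \eqref{eq:random} is the optimal dimension among all subspaces, up to powers of $\log(1/\eps)$. We also prove that for every even $p\geq 4$ enough compensation is available to change the exponent of $\eps$.

The upper bound on the dimension comes from a nonnegative kernel. By combining Gaussian averages of $|z|^p$ at several scales, we remove its low-degree part and obtain a function that is negligible at typical inner products and large on the diagonal. Since this function is nonnegative, the off-diagonal terms cannot cancel the diagonal, however the rows are arranged.

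\subsection{Literature Review}

\citet{dvoretzky} proved that every high-dimensional normed space has almost Euclidean subspaces of large dimension, and \citet{milman} found the optimal dependence on $n$. For general norms and fixed $k$, a polynomial dependence on $1/\eps$ was obtained only recently \citep{km}. For $n$-dimensional subspaces of $L_p$, \citet{flm} obtained dimension of order $\eps^2n^{2/p}$. This was improved to \eqref{eq:random} by \citet{pvz} for $\ell_p^n$ and by \citet{pv} in general. The optimality statements in these two papers concern random subspaces. \citet{pt} computed the limiting distortion of a random subspace of dimension proportional to $n^{2/p}$. In the related problem of approximating $p$-summing norms, they showed that the excess described above persists when the vectors are selected from a random sample of size $e^{o(k)}$ and reweighted. For arbitrary subspaces, we are not aware of an earlier bound $k\leq c(\eps)n^{2/p}$, valid for large $n$, in which $c(\eps)\to0$ as $\eps\to0$.

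Bounds that apply to all embeddings are available in two neighboring settings, both for $p$ not even. If $k$ is fixed and $\eps\to0$, the spherical harmonics method of \citet{blm} gives $n\geq c(k,p)\,\eps^{-2(k-1)/(k+2p)}$, and this is sharp \citep{lia}. It does not capture the growth in $k$. If $\ell_2^k$ is replaced by the \emph{worst} $k$-dimensional subspace of $L_p$, then in high dimension $k^{p/2}/\eps^2$ coordinates are necessary, up to logarithms \citep{lib}. By \eqref{eq:random}, Euclidean space needs fewer, so this result does not apply to it.

For even $p$, isometric embeddings of $\ell_2^k$ correspond to cubature formulas on the sphere \citep{lv,konig}. Formulas with $O(k^2)$ nodes exist for $p=4$ (see also \citealp{abpr}), but for general even $p$ the known ones use far more than $k^{p/2}$ nodes \citep{kuperberg}.

Several ingredients of our proofs are classical. Bounding the size of a configuration through the diagonal of a nonnegative kernel is the method of \citet{dgs}. For random points, the splitting of a kernel matrix into a low-degree part and a diagonal appears in \citet{elkaroui}. The special role of non-even exponents goes back to the equimeasurability theorem of Plotkin and of \citet{rudin}. Our Lemma~\ref{lem:weights} is a dual form of the lower bound of \citet{bernstein} for polynomial approximation of $|t|^p$. The construction for even $p$ starts from the BCH sample space of \citet{abi}, with the bits summed in blocks as in \citet{kuperberg}.

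\section{Preliminaries}

\subsection{Problem Formulation}

All spaces are real, and $|\cdot|$ is the Euclidean norm. For $0<\eps<1$, let $k_p(n,\eps)$ be the largest $k$ for which there is a linear map $T:\R^k\to\R^n$ with
\begin{align}
\label{eq:embedding}
|y|\leq\|Ty\|_p\leq(1+\eps)|y|\qquad\text{for all }y\in\R^k.
\end{align}
Equivalently, $k_p(n,\eps)$ is the largest dimension of a subspace of $\ell_p^n$ within Banach--Mazur distance $1+\eps$ of a Euclidean space. Our goal is to estimate it jointly in $n$ and $\eps$, with $p$ fixed.

It is convenient to describe $T$ by a measure. For a probability measure $\nu$ on the unit sphere $S^{k-1}$, let
\begin{align*}
F_\nu(y)=\int|\ip{u}{y}|^p\,d\nu(u).
\end{align*}
For the uniform measure $\sigma$, the function $F_\sigma$ is a multiple of $|y|^p$. We will see in Lemma~\ref{lem:reduction} that \eqref{eq:embedding} yields a measure $\nu$ on at most $n$ points with $F_\nu$ close to $F_\sigma$.

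\subsection{Notation and Background on Gaussian Smoothing}

The symbols $\lesssim$, $\gtrsim$, $\asymp$ and $C$ involve constants that depend only on $p$. We write
\begin{align*}
\alpha=p/2,\qquad[\alpha]_j=\alpha(\alpha-1)\cdots(\alpha-j+1),\qquad L_\eps=\log(e+1/\eps).
\end{align*}
Note that $L_\eps\geq1$ and $e^{-L_\eps}\leq\eps$. Let $G$ be a standard normal variable and $g$ a standard Gaussian vector in $\R^k$. Put $\gamma_p=\E|G|^p=2^\alpha\Gamma(\alpha+\frac12)/\sqrt\pi$. For a unit vector $v$, define the rescaled coordinate $X_v(u)=\sqrt k\,\ip{u}{v}$.

Gaussian smoothing replaces $|z|^p$ by the function $h(z)=\E|z+G|^p$. Indeed,
\begin{align}
\label{eq:smoothing}
\E F_\nu(x+g)=\int h(\ip{u}{x})\,d\nu(u).
\end{align}
On the real line, $h(z)\lesssim1+|z|^p$ and $|h'(z)|\lesssim1+|z|^{p-1}$. As a convolution with the Gaussian density, $h$ extends to an entire function, and
\begin{align}
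\label{eq:complex}
|h(a+ib)|\leq e^{b^2/2}h(a)\qquad(a,b\in\R).
\end{align}
Expanding $h(z)=e^{-z^2/2}\,\E\big[|G|^pe^{zG}\big]$ and applying Kummer's transformation gives the standard formula
\begin{align}
\label{eq:kummer}
h(z)=\gamma_p\,{}_1F_1\!\left(-\alpha;\tfrac12;-\tfrac{z^2}{2}\right)=\gamma_p\sum_{j\geq0}2^j[\alpha]_j\frac{z^{2j}}{(2j)!}.
\end{align}

\section{Main Result}
\label{sec:main}

We work under the following conditions, in which $\mu$ and $\nu$ are probability measures on $S^{k-1}$.
\begin{enumerate}[label={\bf (A.\arabic*)}]
\item Non-even exponent: $2<p<\infty$, and $p$ is not an even integer.
\item Subgaussian target: $\int\exp(X_v^2/3)\,d\mu\leq2$ for every unit vector $v$.
\item Approximation: for some $0<\delta\leq2^p$, we have $|F_\nu(y)-F_\mu(y)|\leq\delta F_\mu(y)$ for all $y\in\R^k$.
\end{enumerate}

\begin{theorem}
\label{thm:main}
Under (A.1), for all $n\geq1$ and $0<\eps<1$,
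\begin{align}
\label{eq:main}
1+\min\left\{\eps^2n,\ (\eps n)^{2/p}\right\}\ \lesssim\ k_p(n,\eps)\ \lesssim\ L_\eps^3+\min\left\{L_\eps^{3p+8}\,\eps^2n,\ \ L_\eps^2\,(\eps n)^{2/p}\right\}.
\end{align}
\end{theorem}

The left inequality is known. Theorem~1.1 of \citet{pv} states that, for $2<p<\infty$ and $0<\eps<1$, every $n$-dimensional subspace of $L_p$ has a $(1+\eps)$-Euclidean subspace of dimension at least $c(p)\min\{\eps^2n,(\eps n)^{2/p}\}$. We prove the right inequality, which shows that their theorem is optimal as an existence statement, up to the logarithms. These logarithms involve only $\eps$, and not $n$.

The principal term is $L_\eps^2(\eps n)^{2/p}$. It follows from a structural statement: in a good approximation, no direction can receive much of its $p$th moment from large coordinates.

\begin{theorem}[Large coordinates]
\label{thm:tail}
Under (A.1)--(A.3), put $m=\lceil\alpha+3L_\delta\rceil$ and $M=m\sqrt{8(m+1)}\asymp L_\delta^{3/2}$. Then for every unit vector $v$,
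\begin{align}
\label{eq:tail}
\int|X_v|^p\,\ind\{|X_v|\geq M\}\,d\nu\lesssim\delta L_\delta^p.
\end{align}
In particular, if $k\geq M^2$ and $\nu$ is supported on at most $n$ points, then
\begin{align}
\label{eq:atoms}
n\gtrsim\frac{k^{p/2}}{\delta L_\delta^p}.
\end{align}
\end{theorem}

For even exponents the conclusion of Theorem~\ref{thm:main} fails, already for fixed $\eps$.

\begin{theorem}[Even exponents]
\label{thm:even}
Let $p\geq4$ be an even integer and $0<\eps<1$. For all $k\geq k_0(p,\eps)$ there is a map satisfying \eqref{eq:embedding} with $n\lesssim\eps^{-p/(p+1)}k^{p/2}$. Consequently, for all $n\geq n_0(p,\eps)$,
\begin{align*}
k_p(n,\eps)\gtrsim\eps^{2/(p+1)}\,n^{2/p}.
\end{align*}
\end{theorem}

\paragraph{Discussion of the assumptions}
\begin{itemize}
\item Assumption (A.1) enters Theorem~\ref{thm:tail} through a factor $1/|\sin(\pi p/2)|$ in the constant. Theorem~\ref{thm:even} shows that it cannot be dropped for any even $p$.
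\item Assumption (A.2) holds for $\sigma$ and for the uniform measure on $\{\pm k^{-1/2}\}^k$. In both cases the even moments of $X_v$ are at most those of $G$, so the integral is at most $\sqrt3$.
\item Nothing beyond (A.3) is assumed about $\nu$. Its points and its positive weights are arbitrary. The range of $\delta$ is chosen to fit Lemma~\ref{lem:reduction}.
\end{itemize}

\section{Behavior of the Bound}

The two terms in \eqref{eq:random} are equal at $\eps_n=n^{-(p-2)/(2p-2)}$. We look at the two sides of this value separately.

\paragraph{Case $\eps\geq\eps_n$}
Here $(\eps n)^{2/p}\geq n^{1/(p-1)}\gtrsim L_\eps$, so the additive term in \eqref{eq:main} can be absorbed.

\begin{corollary}[Moderate accuracy]
\label{cor:moderate}
Under (A.1), for $\eps_n\leq\eps<1$,
\begin{align*}
(\eps n)^{2/p}\lesssim k_p(n,\eps)\lesssim(\eps n)^{2/p}\log^2(e+1/\eps).
\end{align*}
\end{corollary}

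Together with Theorem~\ref{thm:even}, this identifies the values of $p$ for which random subspaces have the optimal exponent of $\eps$.

\begin{corollary}[Fixed accuracy]
Let $2<p<\infty$ and $c_p(\eps)=\limsup_{n\to\infty}k_p(n,\eps)/n^{2/p}$. Then $c_p(\eps)=\eps^{2/p+o(1)}$ as $\eps\to0$ if and only if $p$ is not an even integer.
\end{corollary}

\begin{exmp}[Rademacher sums]
Suppose that a distribution on $n$ sign vectors reproduces the moment $\E|\sum_{i\leq k}\pm y_i|^p$ of independent signs within a factor $1\pm\delta$, for all $y$. For even $p$, BCH codes do this with $\delta=0$ and $n\leq(2k)^{p/2}$ \citep{abi}. For every other $p>2$ and large $k$, Theorem~\ref{thm:tail} requires $n\gtrsim k^{p/2}/(\delta L_\delta^p)$.
\end{exmp}

\paragraph{Case $\eps<\eps_n$}
Now a single row is no longer the main obstacle, and the distortion comes from the combined fluctuation of all rows. Theorem~\ref{thm:main} shows that $k_p(n,\eps)$ equals $1+\eps^2n$ up to a power of $L_\eps$.

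\begin{exmp}[Polynomial dimensions]
Assume (A.1) and let $k=\lfloor n^a\rfloor$ with $0<a<2/p$. The least distortion of a $k$-dimensional subspace of $\ell_p^n$ is
\begin{align*}
1+n^{-b+o(1)},\qquad b=\min\left\{\frac{1-a}{2},\ 1-\frac{ap}{2}\right\}.
\end{align*}
The two regimes meet at $k=n^{1/(p-1)}$.
\end{exmp}

\section{Proofs}

We first pass from matrices to measures (Section~\ref{sec:reduction}). Theorem~\ref{thm:tail} is proved in Section~\ref{sec:tail}. In Section~\ref{sec:fluct} we use it to obtain the term $\eps^2n$, which completes Theorem~\ref{thm:main}. Section~\ref{sec:even} proves Theorem~\ref{thm:even}. Two one-dimensional computations are left to the Appendix. Throughout, $L=L_\delta$.

\subsection{From Matrices to Measures}
\label{sec:reduction}

\begin{lemma}
\label{lem:reduction}
If \eqref{eq:embedding} holds, then some probability measure $\nu$ supported on at most $n$ points satisfies (A.3) with $\mu=\sigma$ and $\delta=2^p\eps$.
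\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Let $a_i$ be the nonzero rows of $T$, let $Z=\sum_i|a_i|^p$, and let $\nu$ put mass $|a_i|^p/Z$ at $a_i/|a_i|$. Then $\|Ty\|_p^p=ZF_\nu(y)$. Write $F_\sigma(y)=\beta|y|^p$. The average of $F_\nu$ over the unit sphere is also $\beta$, so \eqref{eq:embedding} gives $1\leq Z\beta\leq(1+\eps)^p$. Therefore
\begin{align*}
(1+\eps)^{-p}\leq\frac{F_\nu(y)}{F_\sigma(y)}=\frac{\|Ty\|_p^p}{Z\beta|y|^p}\leq(1+\eps)^p.
\end{align*}
Finally, $1-(1+\eps)^{-p}\leq(1+\eps)^p-1\leq2^p\eps$.
\end{proof}

\subsection{Large Coordinates}
\label{sec:tail}

The following kernel is the main tool of the paper.

\begin{lemma}[A nonnegative kernel]
\label{lem:kernel}
Assume (A.1), and let $m$ and $M$ be as in Theorem~\ref{thm:tail}. There are finitely many numbers $t_r\in(0,1]$ and $\lambda_r\in\R$, with $\sum_r|\lambda_r|\lesssim1$, such that $\Psi(z)=\sum_r\lambda_rh(t_rz)$ satisfies
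\begin{align}
\label{eq:sandwich}
2^{-\alpha-1/2}\,|z|^p\,\ind\{|z|\geq M\}\ \leq\ m^p\,\Psi(z)\ \leq\ \delta\,|z|^pe^{z^2/4}\qquad\text{for all }z\in\R.
\end{align}
\end{lemma}

\begin{remark}
Suppose that $\nu$ has weights $w_i$ at points $u_i$, and consider the matrix with entries $\Psi(\sqrt k\ip{u_i}{u_l})$. We will see that (A.3) bounds each of its weighted row sums by $O(\delta)$. Its entries are nonnegative, and for $k\geq M^2$ its diagonal entries are at least of order $k^{p/2}/m^p$. Hence every $w_i$ is small. For even $p$ no such kernel exists when $\delta$ is small, because $h$ is then a polynomial of fixed degree.
\end{remark}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Let $j=m+1$ and $q(s)=h(\sqrt s)$. By Lemma~\ref{lem:derivative}, for $s>0$,
\begin{align}
\label{eq:rho}
q^{(j)}(s)=[\alpha]_j\,s^{\alpha-j}\rho(s),\qquad\rho(s)=\E\left(1-\frac{2W}{s}\right)_+^{\alpha-1/2},
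\end{align}
where $W$ has the Gamma distribution with shape $j-\alpha$ and unit scale. The function $\rho$ is nonnegative and nondecreasing. Since $\E W<j$, we have $\Prob(W\leq2j)\geq1/2$, and so
\begin{align}
\label{eq:rho-lower}
\rho(s)\geq2^{-\alpha-1/2}\qquad\text{for }s\geq8j.
\end{align}
In the other direction, since $j-\alpha\geq3L$ and $(2/3)^3<1/e$,
\begin{align}
\label{eq:rho-upper}
\rho(s)\leq\Prob(W\leq s/2)\leq e^{s/4}\,\E e^{-W/2}=e^{s/4}(2/3)^{j-\alpha}\leq\delta e^{s/4}.
\end{align}

Take the nodes $r\in[1,m^2]$ and the weights $\lambda_r$ from Lemma~\ref{lem:weights}, and set $t_r=\sqrt r/m$. That lemma, applied to a constant function, gives $\Psi(0)=0$. For $z\neq0$, apply it to $s\mapsto q(sz^2/m^2)$. By \eqref{eq:rho}, there is $\xi\in[1,m^2]$ with
\begin{align*}
\Psi(z)=\frac{(z^2/m^2)^j\,q^{(j)}(\xi z^2/m^2)}{[\alpha]_j\,\xi^{\alpha-j}}=\frac{|z|^p}{m^p}\,\rho\!\left(\frac{\xi z^2}{m^2}\right).
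\end{align*}
By monotonicity,
\begin{align*}
|z|^p\rho(z^2/m^2)\leq m^p\Psi(z)\leq|z|^p\rho(z^2).
\end{align*}
As $M^2/m^2=8j$, the claim follows from \eqref{eq:rho-lower} and \eqref{eq:rho-upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Apply (A.3) at $y=t\sqrt k\,v+g$ and take expectations. By \eqref{eq:smoothing} and (A.2), for $0\leq t\leq1$,
\begin{align*}
\left|\int h(tX_v)\,d(\nu-\mu)\right|\leq\delta\int h(tX_v)\,d\mu\lesssim\delta.
\end{align*}
Since $\sum_r|\lambda_r|\lesssim1$, it follows that $|\int\Psi(X_v)\,d(\nu-\mu)|\lesssim\delta$. The right side of \eqref{eq:sandwich} and (A.2) give $\int\Psi(X_v)\,d\mu\lesssim\delta$. Hence $\int\Psi(X_v)\,d\nu\lesssim\delta$, and the left side of \eqref{eq:sandwich} yields
\begin{align*}
\int|X_v|^p\,\ind\{|X_v|\geq M\}\,d\nu\lesssim m^p\delta\lesssim\delta L^p.
\end{align*}
This is \eqref{eq:tail}. If $\nu$ is supported on at most $n$ points, let $v$ be an atom of mass at least $1/n$. Then $X_v(v)=\sqrt k\geq M$, so the integral is at least $k^{p/2}/n$. This proves \eqref{eq:atoms}.
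\end{proof}

\subsection{Fluctuations}
\label{sec:fluct}

In this section we assume (A.1) and (A.3) with $\mu=\sigma$, and we study the smoothed error
\begin{align*}
f(x)=\int h(\ip{u}{x})\,d(\nu-\sigma)(u).
\end{align*}
By Theorem~\ref{thm:tail}, large coordinates contribute little to $f$. Along any line, the rest is close to a polynomial of low degree. A bound on $f$ therefore implies a bound on its gradient.

\begin{lemma}
\label{lem:gradient}
For all $x\in\R^k$, with $D=1+|x|/\sqrt k$, we have $\sqrt k\,|\nabla f(x)|\lesssim\delta L^{p+5/2}D^p$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:gradient}]
Fix a unit vector $v$, and write $x=|x|v'$ with $|v'|=1$. Let $X=X_v$, $X'=X_{v'}$ and $Y=\ip{u}{x}$, so that $|Y|\leq D|X'|$. We must bound $\varphi'(0)$, where
\begin{align*}
\varphi(t)=f(x+t\sqrt k\,v)=\int h(Y+tX)\,d(\nu-\sigma).
\end{align*}
By (A.3) and \eqref{eq:smoothing}, $|\varphi(t)|\lesssim\delta D^p$ on $[-1,1]$. Split $\varphi=\varphi_0+\varphi_1$ into the integrals over $\{|X|<M\}$ and $\{|X|\geq M\}$.

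On the second set we have $|X|\geq1$, so for $t\in[-1,1]$,
\begin{align*}
h(Y+tX)+|Xh'(Y+tX)|\lesssim D^p\left(|X|^p+|X'|^p\right)\leq D^p\left(2|X|^p+|X'|^p\ind\{|X'|\geq M\}\right).
\end{align*}
The bound \eqref{eq:tail} holds for $\nu$, and also for $\sigma$, which trivially satisfies (A.3). Hence
\begin{align}
\label{eq:phi1}
|\varphi_1(t)|+|\varphi_1'(t)|\lesssim\delta L^pD^p,\qquad|\varphi_0(t)|\lesssim\delta L^pD^p\qquad(-1\leq t\leq1).
\end{align}

The function $\varphi_0$ is entire. On the complex disc $|t|\leq1/M$, \eqref{eq:complex} and (A.3) give
\begin{align*}
|\varphi_0(t)|\lesssim\int(1+|Y|^p)\,d(\nu+\sigma)\lesssim D^p.
\end{align*}
Let $P$ be the Taylor polynomial of $\varphi_0$ at zero of degree $\lceil L\rceil$, and let $I=[-\frac1{3M},\frac1{3M}]$. By Cauchy's estimates, $|\varphi_0-P|\lesssim3^{-L}D^p\leq\delta D^p$ on $I$. Thus $|P|\lesssim\delta L^pD^p$ on $I$. Bernstein's inequality at the midpoint of $I$ gives
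\begin{align*}
|\varphi_0'(0)|=|P'(0)|\leq3M\lceil L\rceil\max_I|P|\lesssim\delta L^{p+5/2}D^p.
\end{align*}
Together with \eqref{eq:phi1}, this bounds $\varphi'(0)=\sqrt k\,\ip{\nabla f(x)}{v}$ for every unit $v$.
\end{proof}

We compare this with a lower bound on the variance of $f$. As in the inequality of \citet{welch}, the lower bound comes from the diagonal terms.

\begin{lemma}
\label{lem:fluct}
If $k\geq M^2$ and $\nu$ is supported on at most $n$ points, then $k\lesssim L^{3p+8}\delta^2n$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:fluct}]
We may assume that $n\leq k/\delta^2$. Let $d=\lceil L\rceil+2$, and let $H$ be the Hermite polynomial of degree $2d$, normalized by $\E H(G)^2=1$. Since $e^{zG-z^2/2}$ is the generating function of the Hermite polynomials, \eqref{eq:kummer} gives
\begin{align*}
\left(\E|G|^pH(G)\right)^2=\gamma_p^2\,\frac{4^d[\alpha]_d^2}{(2d)!}\geq\gamma_p^2\binom{\alpha}{d}^2\gtrsim d^{-p-2}.
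\end{align*}
The last step uses that $\alpha$ is not an integer. By Mehler's formula, the coefficient $b=\E\,h(\sqrt d\,G)H(G)$ equals $(d+1)^\alpha\big(\frac{d}{d+1}\big)^d\,\E|G|^pH(G)$. Hence $b^2\gtrsim d^{-2}$.

The component of $f(\sqrt d\,g)$ in the Gaussian chaos of order $2d$ is $b\int H(\ip{u}{g})\,d(\nu-\sigma)(u)$. For unit vectors, $\E H(\ip{u}{g})H(\ip{u'}{g})=\ip{u}{u'}^{2d}$. Moreover, $\int\ip{u}{u'}^{2d}d\sigma(u)$ does not depend on $u'$ and is at most $(2d/k)^d$. Keeping only the diagonal of $\nu\otimes\nu$, we get
\begin{align*}
\operatorname{Var}f(\sqrt d\,g)\geq b^2\left(\iint\ip{u}{u'}^{2d}\,d\nu\,d\nu-\Big(\frac{2d}{k}\Big)^d\right)\geq b^2\left(\frac1n-\Big(\frac{2d}{k}\Big)^d\right).
\end{align*}
Since $m\geq d\geq3$, we have $k\geq M^2\geq8d^2$ and $k/(2d)\geq e^2$. Therefore
\begin{align*}
\Big(\frac{k}{2d}\Big)^d\geq\frac{k^2}{4d^2}\,e^{2L}\geq\frac{2k}{\delta^2}\geq2n,
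\end{align*}
and so $\operatorname{Var}f(\sqrt d\,g)\gtrsim1/(L^2n)$. On the other hand, the Gaussian Poincar\'e inequality and Lemma~\ref{lem:gradient} give
\begin{align*}
\operatorname{Var}f(\sqrt d\,g)\leq d\,\E|\nabla f(\sqrt d\,g)|^2\lesssim\frac{d\,\delta^2L^{2p+5}}{k}\,\E\Big(1+\sqrt{d/k}\,|g|\Big)^{2p}\lesssim\frac{\delta^2L^{3p+6}}{k}.
\end{align*}
Comparing the two estimates proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The left inequality follows from the result of \citet{pv} quoted in Section~\ref{sec:main} and from $k_p(n,\eps)\geq1$. For the right one, let $k=k_p(n,\eps)$ and take $\nu$ from Lemma~\ref{lem:reduction}. Then $\delta=2^p\eps$ and $L\leq L_\eps$. If $k<M^2$, then $k\lesssim L_\eps^3$. Otherwise \eqref{eq:atoms} gives $k\lesssim L_\eps^2(\eps n)^{2/p}$, and Lemma~\ref{lem:fluct} gives $k\lesssim L_\eps^{3p+8}\eps^2n$.
\end{proof}

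\subsection{Even Exponents}
\label{sec:even}

Now $\alpha\geq2$ is an integer. In a BCH code the rows compensate for each other exactly, but their moments are those of sums of signs and not of Gaussians. We correct the moments by resampling a small fraction of the entries, and we show that most of the compensation survives.

\begin{proof}[Proof of Theorem~\ref{thm:even}]
It suffices to treat $k$ that are powers of two. Let $R$ be a power of two, to be chosen in terms of $p$ and $\eps$. We keep $R$ fixed and take $k$ large. Constants denoted by $C'$ may depend on both $p$ and $R$.

\medskip\noindent\emph{Step 1: the code.}
Let $Q=Rk$ and $n=Q^\alpha$. For $c\in\mathbb F_Q^\alpha$ and $\theta\in\mathbb F_Q$, put
\begin{align*}
\chi_c(\theta)=(-1)^{\operatorname{Tr}(c_1\theta+c_2\theta^3+\cdots+c_\alpha\theta^{p-1})},
\end{align*}
where $\operatorname{Tr}$ is the trace to $\mathbb F_2$. If $S\subset\mathbb F_Q$ is nonempty and has even size at most $p$, then $\prod_{\theta\in S}\chi_c(\theta)$ averages to zero over $c$. Otherwise the power sums of $S$ of odd order below $p$ would vanish. By squaring, so would those of all orders $1,\ldots,p$, and a Vandermonde determinant would force $S\subset\{0\}$. We also use the Weil bound \citep{cu}:
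\begin{align*}
\Big|\sum_\theta\chi_c(\theta)\chi_{c'}(\theta)\Big|\leq(p-2)\sqrt Q\qquad(c\neq c').
\end{align*}

Divide $\mathbb F_Q$ into blocks $I_1,\ldots,I_k$ of size $R$. Choose independent uniform signs $s_\theta$, and define $A_c\in\R^k$ by $A_{c,i}=R^{-1/2}\sum_{\theta\in I_i}s_\theta\chi_c(\theta)$. Then $\ip{A_c}{A_{c'}}$ is a sum of $k$ independent terms bounded by $R$, with total mean $R^{-1}\sum_\theta\chi_c(\theta)\chi_{c'}(\theta)$. By Hoeffding's inequality and a union bound, we can fix the signs so that
\begin{align}
\label{eq:gramA}
\big|\ip{A_c}{A_{c'}}-k\ind\{c=c'\}\big|\leq k^{2/3}\qquad\text{for all }c,c'.
\end{align}

Let $A_*$ be the sum of $R$ independent signs divided by $\sqrt R$. By the first property of the code, an even polynomial of degree at most $p$ has the same average over the vectors $A_c$ as over a vector of $k$ independent copies of $A_*$. In particular, Khintchine's inequality gives
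\begin{align}
\label{eq:khintchine}
\sum_c\ip{A_c}{y}^p\leq\gamma_pn\qquad(|y|=1).
\end{align}

\medskip\noindent\emph{Step 2: correcting the moments.}
We claim that there is $C_0=C_0(p)$ with the following property. If $R\geq2C_0$ and $\eta=C_0/R$, then some symmetric random variable $B$ with $|B|\leq C$ satisfies
\begin{align}
\label{eq:B}
(1-\eta)\,\E A_*^j+\eta\,\E B^j=\E G^j\qquad(0\leq j\leq p).
\end{align}
Indeed, $|\E A_*^j-\E G^j|\leq C/R$, so the required moments of $B$ are within $C/C_0$ of the Gaussian ones. The Gauss--Hermite rule with $p+2$ nodes is symmetric, has positive weights, and reproduces the Gaussian moments up to order $p$. The linear map from the weights of its $\alpha+1$ pairs of nodes to the moments of orders $0,2,\ldots,p$ is invertible, again by Vandermonde. So for large $C_0$, a small change of the weights gives \eqref{eq:B} and keeps them positive.

Independently for all $c$ and $i$, let $x_{c,i}$ equal $A_{c,i}$ with probability $1-\eta$, and an independent copy of $B$ otherwise. Then $\E x_{c,i}^j=(1-\eta)A_{c,i}^j+\eta\E B^j$ is a polynomial in $A_{c,i}$ of degree $j$ and of the same parity as $j$. Hence the expectation of a monomial of degree $p$ in $x_c$ is an even polynomial of degree at most $p$ in $A_c$. By Step~1 and \eqref{eq:B}, its average over $c$ is the corresponding Gaussian moment. Therefore the homogeneous polynomial
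\begin{align*}
P(y)=\sum_c\ip{x_c}{y}^p-\gamma_pn|y|^p
\end{align*}
has mean zero for every $y$. We will show that $\max_{|y|=1}|P(y)|\lesssim\sqrt\eta\,k^\alpha$ with positive probability.

The vectors $w_c=x_c-(1-\eta)A_c$ have independent centered entries bounded by some $K=K(p,R)$. Since $\E B^2=1$, we have $\E|w_c|^2\leq\E|x_c-A_c|^2=\eta(k+|A_c|^2)\leq3\eta k$. By Hoeffding's inequality, the event
\begin{align*}
\mathcal E=\left\{|w_c|^2\leq4\eta k\ \text{ and }\ |\ip{w_c}{w_{c'}}|\leq k^{2/3}\ \text{ for all }c\neq c'\right\}
\end{align*}
has probability tending to one.

Fix a unit vector $y$. Put $a_c=(1-\eta)\ip{A_c}{y}$, $z_c=\ip{w_c}{y}$ and $\Delta_c=(a_c+z_c)^p-a_c^p$. Then
\begin{align}
\label{eq:Delta}
P(y)=\sum_c(\Delta_c-\E\Delta_c),\qquad|\Delta_c|\leq C_1\left(|a_c|^{p-1}|z_c|+|z_c|^p\right),
\end{align}
with $C_1=C_1(p)$. The $z_c$ are independent and subgaussian: $\E e^{4\kappa z_c^2}\leq2$ for $\kappa=1/(16K^2)$. Let $\tau=\tau(p,R)>0$ be a small number, to be chosen in Step~4. Call an index $c$ \emph{heavy} if $\max\{|a_c|,|z_c|\}>\tau\sqrt k$.

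\medskip\noindent\emph{Step 3: heavy rows.}
Apply Gershgorin's theorem to the Gram matrices. By \eqref{eq:gramA}, every set $J$ of at most $k^{1/4}$ indices has $\sum_{c\in J}a_c^2\leq2k$. On $\mathcal E$ it also has $\sum_{c\in J}z_c^2\leq5\eta k$. It follows that at most $2/\tau^2$ indices have $|a_c|>\tau\sqrt k$, and that on $\mathcal E$ at most $7/\tau^2$ indices are heavy. We may therefore take $J$ to be the set of heavy indices, and \eqref{eq:Delta} gives
\begin{align}
\label{eq:heavy}
\sum_{c\text{ heavy}}|\Delta_c|\leq C_1\left((2k)^{(p-1)/2}(5\eta k)^{1/2}+(5\eta k)^{p/2}\right)\lesssim\sqrt\eta\,k^\alpha\qquad\text{on }\mathcal E.
\end{align}
The constant here does not depend on $R$ or $\tau$.

Each index with $|a_c|>\tau\sqrt k$ has $\E|\Delta_c|\leq C'k^{(p-1)/2}$. Every other index is heavy with exponentially small probability. Hence, uniformly in $y$,
\begin{align}
\label{eq:heavy-mean}
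\sum_c\E\big[|\Delta_c|\ind\{c\text{ heavy}\}\big]=o(k^\alpha).
\end{align}

\medskip\noindent\emph{Step 4: the other rows.}
The variables $Y_c=\Delta_c\ind\{c\text{ not heavy}\}$ are independent. Put
\begin{align*}
\Lambda=\frac{2+\log(1+4p)}{\sqrt\eta},\qquad t=\Lambda k^{1-\alpha},\qquad b_c=C_1t\,|a_c|^{p-1}\ind\{|a_c|\leq\tau\sqrt k\}.
\end{align*}
Take $\tau$ so small that $C_1\Lambda\tau^{p-2}\leq\kappa$. Then \eqref{eq:Delta} gives
\begin{align*}
t|Y_c|\leq b_c|z_c|+\min\left\{C_1t|z_c|^p,\ \kappa z_c^2\right\}.
\end{align*}
We claim that, with $C'$ independent of $\tau$,
\begin{align}
\label{eq:mgf}
\log\E e^{\pm t(Y_c-\E Y_c)}\leq C'(b_c^2+t^2).
\end{align}
If $b_c\leq1$, the inequality $e^x\leq1+x+x^2e^{|x|}/2$ bounds the left side by
\begin{align*}
\E\left[\left(b_c^2z_c^2+C_1^2t^2z_c^{2p}\right)e^{|z_c|+\kappa z_c^2}\right]\leq C'(b_c^2+t^2).
\end{align*}
If $b_c>1$, use $t|Y_c|\leq b_c^2/(4\kappa)+2\kappa z_c^2$. By Jensen's inequality, the left side is then at most $2\log\E e^{t|Y_c|}\leq C'b_c^2$. This proves \eqref{eq:mgf}.

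By \eqref{eq:khintchine}, and because $\alpha\geq2$,
\begin{align*}
\sum_cb_c^2\leq C_1^2t^2(\tau\sqrt k)^{p-2}\gamma_pn\leq C'\tau^{p-2}k,\qquad nt^2=R^\alpha\Lambda^2k^{2-\alpha}\leq C'.
\end{align*}
So for small $\tau$ and large $k$, the right sides of \eqref{eq:mgf} add up to at most $k$. Markov's inequality gives
\begin{align}
\label{eq:light}
\Prob\Big(\Big|\sum_c(Y_c-\E Y_c)\Big|>\sqrt\eta\,k^\alpha\Big)\leq2e^{k-\Lambda\sqrt\eta\,k}=2e^{-k}(1+4p)^{-k}.
\end{align}

\medskip\noindent\emph{Step 5: conclusion.}
The sphere has a $\frac1{2p}$-net with at most $(1+4p)^k$ points. By \eqref{eq:heavy}, \eqref{eq:heavy-mean} and \eqref{eq:light}, with probability tending to one, $|P|\lesssim\sqrt\eta\,k^\alpha$ on this net. A homogeneous polynomial of degree $p$ satisfies $\max_{|y|\leq1}|\nabla P|\leq p\max_{|y|\leq1}|P|$ \citep{kellogg}. Hence the maximum of $|P|$ on the sphere is at most twice its maximum on the net, and
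\begin{align*}
\max_{|y|=1}\left|\frac{1}{\gamma_pn}\sum_c\ip{x_c}{y}^p-1\right|\lesssim\frac{\sqrt\eta\,k^\alpha}{n}\lesssim R^{-(p+1)/2}.
\end{align*}
Choose $R\asymp\eps^{-2/(p+1)}$ with a large enough constant. Then a multiple of the matrix with rows $x_c$ satisfies \eqref{eq:embedding}, and $n=(Rk)^\alpha\lesssim\eps^{-p/(p+1)}k^{p/2}$. The bound on $k_p(n,\eps)$ follows by appending zero rows.
\end{proof}

\section{Further Discussion}

For $p>2$ not even, Theorem~\ref{thm:main} determines the powers of $n$ and $\eps$ in Dvoretzky's theorem for $\ell_p^n$. It does not determine the logarithmic factors, and we do not know whether they are needed. The factor $L_\eps^2$ in Corollary~\ref{cor:moderate} arises because the kernel $\Psi$ must vanish to order about $\log(1/\eps)$ at the origin. We have not tried to optimize the exponent $3p+8$.

For even $p$, Theorem~\ref{thm:even} shows that random subspaces are not optimal, but it does not identify the optimal dependence on $\eps$. For $p=4$ there is no dependence at all. The same holds for a larger even $p$ if the sphere has positive cubature formulas of degree $p$ with $O(k^{p/2})$ nodes. Conversely, any bound $c_p(\eps)\to0$ for an even $p$ would show that such formulas do not exist. Our kernel degenerates at exactly these exponents, so such a bound would require a different argument.

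\appendix

\section{Lemmas}

Both lemmas assume (A.1), so that $\alpha>1$ is not an integer. The first says that, as a function of $s=z^2$, the smoothed kernel has high derivatives of the same sign as those of $s^\alpha$.

\begin{lemma}
\label{lem:derivative}
Let $q(s)=h(\sqrt s)$ and let $j>\alpha$ be an integer. Let $W$ have density $w^{j-\alpha-1}e^{-w}/\Gamma(j-\alpha)$ on $(0,\infty)$. Then for $s>0$,
\begin{align*}
q^{(j)}(s)=[\alpha]_j\,s^{\alpha-j}\,\E\left(1-\frac{2W}{s}\right)_+^{\alpha-1/2}.
\end{align*}
\end{lemma}

\begin{proof}
Differentiating the series \eqref{eq:kummer} term by term in $s=z^2$ gives
\begin{align*}
q^{(j)}(s)=\gamma_p\,2^{-j}[\alpha]_j\,\frac{\sqrt\pi}{\Gamma(j+\frac12)}\;{}_1F_1\!\left(j-\alpha;\,j+\tfrac12;\,-\tfrac s2\right).
\end{align*}
For $b>a>0$, Euler's integral representation reads
\begin{align*}
{}_1F_1(a;b;x)=\frac{\Gamma(b)}{\Gamma(a)\Gamma(b-a)}\int_0^1e^{xt}\,t^{a-1}(1-t)^{b-a-1}\,dt.
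\end{align*}
We use it with $a=j-\alpha$ and $b-a=\alpha+\frac12$. Since $\gamma_p\sqrt\pi=2^\alpha\Gamma(\alpha+\frac12)$, we obtain
\begin{align*}
q^{(j)}(s)=[\alpha]_j\,\frac{2^{\alpha-j}}{\Gamma(j-\alpha)}\int_0^1e^{-st/2}\,t^{j-\alpha-1}(1-t)^{\alpha-1/2}\,dt.
\end{align*}
The substitution $w=st/2$ finishes the proof.
\end{proof}

The second lemma provides a divided difference of high order that takes the value one on $s^\alpha$, and whose weights stay bounded as the order grows.

\begin{lemma}
\label{lem:weights}
Let $m>\alpha$ be an integer, $j=m+1$, and $\mathcal R=\{2,3\}\cup\{1^2,2^2,\ldots,m^2\}$. There are real numbers $(\lambda_r)_{r\in\mathcal R}$, with $\sum_r|\lambda_r|\lesssim1$ uniformly in $m$, that have the following property. For every real $\phi\in C^j[1,m^2]$ there is $\xi\in[1,m^2]$ such that
\begin{align*}
\sum_{r\in\mathcal R}\lambda_r\phi(r)=\frac{\phi^{(j)}(\xi)}{[\alpha]_j\,\xi^{\alpha-j}}.
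\end{align*}
\end{lemma}

\begin{proof}
The $j+1$ points of $\mathcal R$ are the zeros of
\begin{align*}
\omega(s)=(s-2)(s-3)\prod_{l=1}^m\left(1-\frac{s}{l^2}\right).
\end{align*}
Thus $\mathcal D\phi=\sum_r\phi(r)/\omega'(r)$ is a nonzero multiple of the divided difference of order $j$ at these points. For $1\leq l\leq m$, direct multiplication gives
\begin{align*}
|\omega'(l^2)|=\frac{|l^2-2|\,|l^2-3|}{2l^2}\cdot\frac{(m-l)!\,(m+l)!}{(m!)^2}\gtrsim l^2,
\end{align*}
because the second fraction is at least one. Also, $|\omega'(2)|$ and $|\omega'(3)|$ are at least $\prod_{l\geq2}(1-3/l^2)>0$. Hence $\sum_r1/|\omega'(r)|\lesssim1$.

Next, integrate $z^\alpha/\omega(z)$ over a keyhole contour around the negative real axis. The circular arcs contribute nothing in the limit, since $\alpha>0$ and $\deg\omega=m+2>\alpha+1$. The residue theorem gives
\begin{align*}
|\mathcal D(s^\alpha)|=\frac{|\sin\pi\alpha|}{\pi}\int_0^\infty\frac{x^\alpha}{\omega(-x)}\,dx.
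\end{align*}
The integrand is positive, and $\omega(-x)\leq12e^{\pi^2/6}$ for $0\leq x\leq1$. By (A.1), $|\mathcal D(s^\alpha)|\gtrsim1$.

Set $\lambda_r=1/(\omega'(r)\,\mathcal D(s^\alpha))$, so that $\sum_r|\lambda_r|\lesssim1$. Given $\phi$, let $c=\sum_r\lambda_r\phi(r)$. Then $\mathcal D(\phi-cs^\alpha)=0$. By the mean value theorem for divided differences, the $j$th derivative of $\phi(s)-cs^\alpha$ vanishes at some $\xi\in[1,m^2]$, which is the claim.
\end{proof}

\end{document}
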